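# String isomorphism under linear groups in time $p^{o(n^2)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a prime $p$. We show that isomorphism of two functions on $\mathbb F_p^n$, given as tables, under any subgroup of $\mathrm{GL}(n,p)$ can be decided in time $p^{O(n^{2-1/600})}$. This answers a question of Babai for every fixed $p$. In particular, affine equivalence of $n$-variable Boolean functions is decidable in time $2^{o(n^2)}$.

## 1. Introduction

A *string* on a set $D$ is a function from $D$ to a finite alphabet. Groups act on the right, and $f^g(x^g)=f(x)$. The String Isomorphism problem asks for
$$\mathrm{Iso}_G(f,f')=\{g\in G: f^g=f'\},$$
which is empty or a coset. We study it for $G\le\mathrm{GL}(n,p)$ acting on $V=\mathbb F_p^n$. The strings have length $N=p^n$, and brute force takes time $p^{n^2+O(n)}=N^{O(\log N)}$. In the concluding section of his paper on graph isomorphism, Babai [2] asked whether time $p^{o(n^2)}$, or even polynomial time, is possible for $G=\mathrm{GL}(n,p)$.

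**Previous results.** To our knowledge, all previous worst-case bounds have the form $p^{\Theta(n^2)}$.

- Enumerating complete flags and applying Luks's algorithm [11] gives $p^{n^2/2+O(n)}$. This is the analogue of the composition-series method of Rosenbaum and Wagner (see [13]). Collision techniques [14] affect only the constant in the exponent.
- Babai's algorithm [2] and the recent $N^{O(\log N)}$ algorithm for graph isomorphism [18] do not improve on brute force here. Le Gall and Rosenbaum [9] singled out linear composition factors as a barrier for Luks's method.
- Luks [12] decides equivalence of Boolean functions under permutations of the variables in time $2^{O(n)}$.
- Qiao and Zhang (2026; see [17]) solve group isomorphism in polynomial time and 3-tensor isomorphism in time $p^{O(n)}$. Those structures have descriptions of size $\mathrm{poly}(n)$, whereas an arbitrary string on $V$ does not.

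**Theorem 1.** *Fix a prime $p$. Given generators of $G\le \mathrm{GL}(n,p)$ and strings $f,f'$ on $\mathbb F_p^n$, one can compute $\mathrm{Iso}_G(f,f')$ in time*
$$p^{O(n^{2-1/600})}=N^{O((\log N)^{1-1/600})}.$$

**Corollary 2.** *For fixed $q$, the following are decidable in time $q^{O(n^{2-1/600})}$ plus a polynomial in the input length:*

1. *linear and affine equivalence of functions on $\mathbb F_q^n$ given as tables;*
2. *affine, extended-affine and CCZ equivalence of maps $\mathbb F_q^n\to\mathbb F_q^n$;*
3. *monomial equivalence of $n$-dimensional linear codes of any length;*
4. *isomorphism of $n\times\dots\times n$ tensors of any fixed order.*

*Proof.* Restrict scalars to the prime field, and embed an affine space as a hyperplane coset in a vector space. For (2), use the indicator of the graph. For (3), colour a vector by the number of generator-matrix columns proportional to it. For (4), use the table of the multilinear form. ∎

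The exponent is not optimized, and we do not obtain polynomial time. The proof uses the classification of finite simple groups.

**Method.** Rosenbaum [13] splits a solvable group into a part handled by Luks's algorithm and a part handled by enumeration, and combines the two although the group is not their direct product. We apply this idea to the acting group. Its normal $p$-subgroup is left to Luks's algorithm, and its small irreducible constituents are enumerated. What remains is a product of a few large classical groups, where neither method works.

Two new results handle these groups. Section 4 extracts from the string a nonconstant colouring of short tuples in their natural modules. Section 3 shows that any such colouring lets us shrink the group by much more than the cost of branching. These steps play the roles of Babai's local certificates and Split-or-Johnson routine. Section 3 is modelled on Zilber's indecomposability theorem and the Hrushovski–Pillay theorem [5], made quantitative by the polynomial Freiman–Ruzsa theorem [3].

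## 2. Preliminaries

Put $z=\lfloor n^{1/600}\rfloor$. We assume that $n$ is sufficiently large. Implied constants depend only on $p$. Logarithms are to base $p$, and $\dim$ means dimension over $\mathbb F_p$ unless stated otherwise. We write $G_{(\bar a)}$ for the pointwise stabilizer of a tuple $\bar a$, and $G^\infty$ for the last term of the derived series.

### 2.1 Quoted results

**(T1)** We use standard permutation-group algorithms [15]. String isomorphism under a $p$-group takes time polynomial in the degree [11].

**(T2)** Call a subspace $U$ of an $\mathbb F_p$-space *$\Lambda$-close* to a nonempty set $X$ if some coset of $U$ contains at least $p^{-\Lambda}\max(|X|,|U|)$ points of $X$. The *energy* $E(X)$ is the number of solutions of $x_1+x_2=x_3+x_4$ in $X$.

If $\Lambda\ge1$ and $E(X)\ge p^{-\Lambda}|X|^3$, then some subspace is $O(\Lambda)$-close to $X$. This is the Balog–Szemerédi–Gowers theorem [16] followed by the polynomial Freiman–Ruzsa theorem [3]. The hypothesis holds if $|X+X|\le p^\Lambda|X|$.

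We also use Plünnecke's inequality [16]: if $|Y+X|\le K|Y|$, then the $j$-fold sumset of $X$ has size at most $K^j|Y|$.

**(T3)** Simultaneous isometry of two lists of $O(m)$ quadratic forms on $\mathbb F_p^m$ is decidable in time $p^{O(m^{3/2})}$. See [6] for odd $p$ and [4, Theorem 1.3] for $p=2$.

A *classical group* is one of $\mathrm{SL},\mathrm{SU},\mathrm{Sp},\Omega$ on its natural module $W=F^d$, where $F$ has characteristic $p$. In the last three cases the associated sesquilinear form is nondegenerate. Let $\widetilde S$ be the group of semilinear similarities belonging to a classical group $S$. In (T4) and (T5), $d$ is large.

**(T4)** (Aschbacher [1], Liebeck [10]; see [8, Theorems 1.2.1 and 5.2.4].) If $L\le\widetilde S$ does not contain $S$, then one of the following holds.

1. $L$ fixes a proper nonzero $F$-subspace.
2. $L$ permutes the summands of a decomposition into $t\ge2$ subspaces of equal dimension.
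3. $L$ preserves a decomposition $W_1\otimes_F W_2$ without swapping the factors, where $2\le\dim_FW_1\le\dim_FW_2$.
4. $L$ permutes the scalar multiples of the span $W_0$ of an $F$-basis over a proper subfield.
5. $L\le\widetilde{S'}$ for another classical group $S'$ on $W$. Either $S'$ is defined over a proper extension of $F$; or $S=\mathrm{SL}$ and $S'$ preserves a form over $F$; or $p=2$, $S=\mathrm{Sp}$ and $S'=\Omega$.
6. $|L|\le|F|^{O(d\log d)}$.

**(T5)** Classical groups are quasisimple, and $|\widetilde S:S|\,|Z(S)|\le|F|^{O(1)}$ [8]. We have $H^1(S,W)=0$ unless $S=\mathrm{Sp}$ and $p=2$ [7].

Suppose $L\le\prod S_j$ projects onto every classical factor. Then $L\le L^\infty Z(\prod S_j)$, and $L^\infty$ is a direct product of diagonal subgroups. The natural modules along one diagonal are isomorphic or dual over $\mathbb F_p$. This follows from Scott's lemma on subdirect products of simple groups, since isomorphisms of the simple quotients are induced by semilinear similarities and duality [8].

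### 2.2 Classical products

A *classical product* $S$ is a direct product of at most $z$ classical groups, each with $d\ge 2n/(3z)$, $|F|\le p^z$ and $\dim W\le n$. If $p=2$, symplectic factors are excluded.

The *sorts* of $S$ are the natural modules of its factors, together with their duals for factors of type $\mathrm{SL}$. Each sort $W$ has a field $F$ and a pairing $B:W\times W^\dagger\to F$. Here $W^\dagger$ is the dual sort in type $\mathrm{SL}$, and $W^\dagger=W$ otherwise. In type $\Omega$, let $Q$ be the quadratic form, with polar form $B$. Put $Q(x)=B(x,x)$ in type $\mathrm{SU}$, and $Q=0$ in the other types.

Each entry of a *tuple* belongs to a specified sort. Spans $\langle\bar a\rangle$ and linear independence are taken over $F$, sort by sort. Different factors are regarded as orthogonal. A span is *nondegenerate* if the pairings restrict to perfect pairings on it. A *hyperbolic pair* is $(x,y)\in W\times W^\dagger$ with $Q(x)=Q(y)=0$ and $B(x,y)=1$.

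All tuples will have length at most $n/z^3$. We use these standard consequences of Witt's theorem.

- A tuple of length $j$ lies in a nondegenerate span of at most $2j$ vectors. The pointwise stabilizer of that span is the product of the classical groups on its orthogonal complement.
- A linear bijection between the spans of two tuples that preserves $B$ and $Q$ extends to an element of $S$. (Determinant, spinor norm and Dickson invariant can be corrected on an orthogonal complement.)

Thus the $S_{(\bar a)}$-orbit of $x\in W\setminus\langle\bar a\rangle$ consists of all vectors outside $\langle\bar a\rangle$ with the same $Q$-value and the same pairings with $\bar a$. It follows that
$$|x^{S_{(\bar a)}}|\ \ge\ |W|\,|F|^{-2|\bar a|-4}\ \ge\ p^{n/(2z)}.\tag{1}$$
Indeed, take a nondegenerate span $T$ of at most $2|\bar a|+2$ vectors containing $\bar a$ and $x$. The orbit contains $x+u$ for every $u\in T^\perp\cap W$ with $Q(u)=0$. Such $u$ have density at least $|F|^{-2}$ in $T^\perp\cap W$.

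### 2.3 Three lemmas

**Lemma 3.** *If a subgroup $A$ of a classical product $S$ has the same orbits as $S$ on tuples of length at most $z/2$, then $A=S$.*

*Proof.* Apply (T4) to the projection of $A$ on one factor.

Case 1 contradicts irreducibility of that factor. Cases 2–4 give an invariant set of at most $d|F|^{d/2+2}$ nonzero vectors, contradicting (1). Case 6 is impossible because, by (1), some orbit of tuples has size at least $|F|^{dz/5}$.

In case 5, an additional form is impossible because $\mathrm{SL}$ is transitive on independent pairs. If the projection is semilinear over an extension $F'$, the stabilizer of $x\ne0$ preserves $F'x$. Either $F'x=W$ and we are in case 6, or $|F'x|\le|W|^{1/2}$, contradicting (1).

So $A$ projects onto every factor. If $A\ne S$, two factors lie on one diagonal in (T5). A pair of corresponding nonzero vectors then has an $A$-orbit of size at most $|W||F|^2$, again contradicting (1). ∎

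**Lemma 4.** *Let $\emptyset\neq X\subseteq\mathbb F_p^m$ and $\Lambda\ge1$. There are $p^{O(\Lambda m)}$ subspaces $\Lambda$-close to $X$, and they can be listed in time $p^{O(\Lambda m)}$.*

*Proof.* Put $\epsilon=p^{-\Lambda}$. Call an affine subspace $A$ *good* for a probability distribution $\nu$ if
$$\sum_{x\in A}\min(\nu(x),1/|A|)\ge\epsilon.$$
For $\nu$ uniform on $X$, the good affine subspaces are exactly the cosets in the definition of closeness.

Fix any $\nu$ and a size $s$. The set $Z=\{x:\nu(x)\ge\epsilon/(2s)\}$ has at most $2s/\epsilon$ points. Each good $A$ of size $s$ contains at least $\epsilon s/2$ of them. By inclusion–exclusion, there cannot be $\lceil8/\epsilon^2\rceil$ such subspaces whose pairwise intersections all have size at most $\epsilon^3s/21$.

Take a maximal family with this intersection property. Every good $A$ of size $s$ meets some member in codimension $O(\Lambda)$, which leaves $p^{O(\Lambda m)}$ possibilities.

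Goodness is preserved by pushing forward along linear maps. As in the Goldreich–Levin algorithm, we can therefore list the good subspaces for the first $1,2,\dots,m$ coordinates in turn. Each has only $p^{O(m)}$ lifts to one more coordinate. ∎

**Lemma 5.** *Let $S$ be a classical product, $\Gamma=S_{(\bar c)}$, and $M$ a direct sum of at most $z^3+1$ sorts, with repetitions allowed. For $\mathbb F_p$-subspaces $U,U'\le M$, the set $\{\gamma\in\Gamma:U^\gamma=U'\}$ can be computed in time $p^{O(n^2/z)}$.*

*Proof.* Assume $\dim U=\dim U'$. Let $E$ be the direct sum of all sorts and $M/U$. Equip $E$ with:

- the projections to its summands, and multiplication by a field generator on each sort;
- the maps from the summands of $M$ to $M/U$;
- the $\mathbb F_p$-coordinates of the forms $B$ and $Q$.

Isomorphisms between the structures for $U$ and $U'$ correspond to the elements that carry $U$ to $U'$ in the product of the full isometry groups.

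Encode this structure by quadratic forms on $E\oplus E\oplus E^*\oplus E^*$, with coordinates $(x_1,x_2,\xi_1,\xi_2)$. Start with the four forms $\xi_i(x_j)$. Intersections of their polar radicals recover the four summands, so their common isometry group is $\mathrm{GL}(E)$. Encode an endomorphism $T$ by $\xi_1(Tx_1)$, a bilinear form $b$ by $b(x_1,x_2)$, and a quadratic form $q$ by $q(x_1)$.

The dimension is $m=O(nz^3)$, so (T3) applies within the time bound. Appending products $l_1l_i$ of linear forms prescribes the images of $l_1,l_2,\dots$ up to a common sign, and $-1$ is always an isometry. A stabilizer-chain search therefore finds the whole coset with $p^{O(m)}$ decision calls. Finally, intersect with $S$, which has index $p^{O(z)}$ in the product of the isometry groups, and fix $\bar c$. ∎

## 3. A nonconstant colouring yields progress

**Proposition 6.** *Let $S$ be a classical product, $|\bar c|\le z^2$, and $\Gamma=S_{(\bar c)}$. Let $\chi,\chi'$ be colourings of a $\Gamma$-orbit of tuples of length at most $6z^2$, with $\chi$ nonconstant.*

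*In time $p^{O(n^2/z)}$ one can find a proper subgroup $\Gamma'<\Gamma$ and at most $|\Gamma:\Gamma'|^{1/z}$ right cosets of it that cover $\mathrm{Iso}_\Gamma(\chi,\chi')$. Either $\Gamma'$ is the pointwise stabilizer of a tuple, or $|\Gamma:\Gamma'|\ge p^{nz}$.*

We use the parameters
$$\ell=z^{253},\qquad(\Delta_0,\Delta_1,\Delta_2,\Delta_3)=n\,(z^{-250},z^{-110},z^{-40},z^{-5}),\qquad\eta=\Delta_0\ge z^{350}.$$
For $i=0,1,2$, put
$$\Lambda_i=z^{14}\Delta_i,\qquad u_i=z^{10}\sqrt{n\Delta_i}=\Delta_{i+1}/z^5 .$$
Note that $\Lambda_i\le u_i$.

### 3.1 The procedure

Run Weisfeiler–Leman refinement on tuples of length at most $\ell$, until the colour of a tuple determines:

- its $\Gamma$-orbit, and its $\chi$-value where defined;
- the colour of every tuple of length at most $\ell$ formed by prescribed linear combinations of its entries and those of $\bar c$;
- the number of its one-entry extensions of each colour, if its length is less than $\ell$.

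Do this for $\chi'$ in parallel, with common colour names. It takes time $p^{O(n\ell)}$, and isomorphisms preserve the resulting colours.

The *class* of $\bar x$ over $\bar a$ is the set of $\bar y$ such that $(\bar a,\bar y)$ has the colour of $(\bar a,\bar x)$. Let $h(\bar x\mid\bar a)$ be the logarithm of its size. By the three properties, a prescribed linear substitution maps a class onto a class, with fibres of equal size. Hence
$$h(\bar x,\bar y\mid\bar a)=h(\bar x\mid\bar a)+h(\bar y\mid\bar a,\bar x),$$
and adding parameters cannot increase $h$. Classes refer to $\chi$ unless stated otherwise.

We apply two tests.

**Test 1.** Look for a class $Z$ over the empty tuple, contained in a $\Gamma$-orbit $O$, with $|Z|^z<|O|$.

If there is one, fix $\bar a\in Z$ and take $\Gamma'=\Gamma_{(\bar a)}$. Every isomorphism sends $\bar a$ into the corresponding class for $\chi'$. If that class has a different size, there is no isomorphism. Otherwise we obtain $|Z|$ cosets.

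**Test 2.** Consider each $i\in\{0,1,2\}$ and each colour of tuples $(\bar a,\bar x)$, split so that $1\le|\bar x|\le z^3+1$. As $\bar a$ varies, this colour defines classes in a fixed direct sum of sorts. List all subspaces that are $\Lambda_i$-close to one of these classes. By Lemma 4 the list has size
$$p^{O(n\ell+\Lambda_inz^3)}\le p^{z^{18}n\Delta_i}.$$
Using Lemma 5, look for a member $U$ with $|U^\Gamma|\ge p^{u_i^2}=p^{z^{20}n\Delta_i}$.

If there is one, let $\Gamma'$ be its stabilizer. Every isomorphism sends $U$ into the corresponding list for $\chi'$, and Lemma 5 supplies the cosets.

Both tests run within the time bound, and success of either gives the required output. **For the rest of this section, assume that both fail.** We derive a contradiction.

### 3.2 Algebraic vectors

Call a vector $x$ *algebraic over* $\bar a$ if $h(x\mid\bar a)\le n/z^3$. Let $\mathrm{acl}(\bar a)$ be the span of these vectors; it contains $\bar c$. Let $\mathrm{rk}(\bar a)$ be its $F$-dimension modulo $\langle\bar c\rangle$, summed over the sorts.

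**Lemma 7.** *If $|\bar a|\le3z^{250}$, then $\mathrm{rk}(\bar a)\le4z^2|\bar a|$. In particular, $\mathrm{acl}(\emptyset)=\langle\bar c\rangle$, and each sort contains at most $p^\eta$ vectors of $\mathrm{acl}(\bar a)$.*

*Proof.* Suppose $\bar x$ consists of $k=4z^2|\bar a|+1$ algebraic vectors independent over $\bar c$. Its orbit has size at least $p^{kn/(2z)}$ by (1). Since Test 1 fails,
$$\frac{kn}{2z^2}\le h(\bar x)\le n|\bar a|+\frac{kn}{z^3}.$$
This forces $k\le4z^2|\bar a|$, a contradiction. The last assertion follows from $z(z^2+12z^{252})\le\eta$. ∎

**Lemma 8.** *Let $i\in\{0,1,2\}$, and let $W,W'$ be sorts.*

*(a) If an $\mathbb F_p$-subspace $U\le W$ has $\dim U\ge n/z^4$ and $|U^\Gamma|<p^{u_i^2}$, then its codimension is $O(zu_i)$.*

*(b) Suppose an $\mathbb F_p$-linear map $L:W'\to W$ has fewer than $p^{u_i^2}$ conjugates under $\Gamma$. Then $L-\lambda$ has rank $O(zu_i)$, where $\lambda$ is some $F$-scalar if $W'=W$, and $\lambda=0$ otherwise.*

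*Proof.* Put $u=\lceil u_i\rceil$.

(a) Choose $u$ vectors of $U$ independent over $\bar c$. By (1), the orbit of this tuple has size at least $(|W|p^{-3zu})^u$. Each conjugate of $U$ contains at most $|U|^u$ tuples. Therefore $u(\operatorname{codim}U-3zu)<u^2$.

(b) Greedily choose $v_1,v_2,\dots$ so that all the vectors $v_j,Lv_j$ together are independent over $\bar c$. Suppose we reach $u$ choices. The stabilizer of $\bar v$ then moves $L\bar v$ to at least $p^{un/(2z)}>p^{u^2}$ tuples, and these come from distinct conjugates of $L$. This is impossible, so the process stops earlier.

Put $T=\langle\bar c,\bar v,L\bar v\rangle$, which has dimension $O(zu)$. If $W'\ne W$, then $Lv\in T$ for all $v\in W'\setminus T$, so the image of $L$ lies in $T$.

If $W'=W$, then $Lv\equiv\lambda(v)v\pmod T$ for each $v\notin T$, with $\lambda(v)\in F$. Additivity gives $\lambda(v)=\lambda(v+v')=\lambda(v')$ whenever $v,v'$ are independent modulo $T$. So $\lambda$ is constant, and the image of $L-\lambda$ lies in $T$. ∎

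Call $\bar b$ *slow* if $|\bar b|\le2z^{250}$ and
$$\mathrm{rk}(\bar b,\bar e)\le\mathrm{rk}(\bar b)+8z^2|\bar e|\quad\text{whenever }|\bar e|\le z^{10}.$$
The empty tuple is slow by Lemma 7. The next lemma says that an algebraic function on a dense class is nearly linear.

**Lemma 9.** *Let $\bar b$ be slow, $i\in\{0,1,2\}$, and $M$ a direct sum of $j$ sorts, where $1\le j\le z^3$. Suppose $y\in M$ satisfies $h(y\mid\bar b)\ge\dim M-j\Delta_i$, and $x\in W$ is algebraic over $(\bar b,y)$. Then some $F$-linear combination $\lambda(y)$ of the entries of $y$ of sort $W$ satisfies*
$$h(x-\lambda(y)\mid\bar b)\le\Delta_{i+1}/2.$$

*Proof.* Let $P$ and $Y$ be the classes of $(y,x)$ and $y$ over $\bar b$. The fibres of $P\to Y$ have size at most $p^\eta$. Choose $\phi:Y\to W$ with graph inside $P$, and extend it by zero to $M$.

Put $t=17z^2j$. Choose $v_1,\dots,v_t,w_1,\dots,w_t\in M$ uniformly and independently. By Jensen's inequality, all $t^2$ sums $v_k+w_l$ lie in $Y$ with probability at least $(|Y|/|M|)^{t^2}$.

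In that event, the vectors $\phi(v_k+w_l)$ are algebraic over $(\bar b,\bar v,\bar w)$. Since $\bar b$ is slow and $8z^2\cdot2tj<t^2$, they satisfy a nontrivial $F$-linear relation with right-hand side in $\mathrm{acl}(\bar b)$. There are at most $p^{zt^2+\eta}$ such relations.

Fix the most likely relation. By averaging, fix all variables except one pair $(v_k,w_l)$ with nonzero coefficient. We obtain functions $\psi,\psi':M\to W$ such that
$$v+w\in Y\quad\text{and}\quad\phi(v+w)=\psi(v)+\psi'(w)$$
for a fraction $\kappa\ge p^{-O(z^{13}\Delta_i)}$ of the pairs $(v,w)\in M^2$.

Thus at least $\kappa|M|^2$ pairs from the graphs of $\psi$ and $\psi'$ have their sum in $P$. Two applications of Cauchy–Schwarz give
$$E(P)\ge\kappa^4|M|^3\ge\kappa^4p^{-3\eta}|P|^3.$$
By (T2), some $U\le M\oplus W$ is $\Theta$-close to $P$, with $\Theta=O(z^{13}\Delta_i)$.

Let $U_0=U\cap(0\oplus W)$. A coset of $U$ contains at most $p^\eta|U|/|U_0|$ points of $P$, so $|U_0|\le p^{\Theta+\eta}$. Extend a complement of $U_0$ in $U$ to the graph of an $\mathbb F_p$-linear map $L:M\to W$. Some coset of this graph contains at least $p^{-2\Theta-\eta}|P|$ points of $P$. Since $|P|\ge p^{-j\Delta_i}|M|$, the graph is $\Lambda_i$-close to $P$.

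Test 2 fails, so Lemma 8(b) applies to each component of $L$. Hence $L-\lambda$ has rank $O(z^4u_i)$ for some $\lambda$ of the stated form. It follows that $x-\lambda(y)$ takes a single value on a fraction at least $p^{-\Lambda_i-O(z^4u_i)}$ of $P$. This substitution maps $P$ uniformly onto a class. That class therefore has logarithmic size $O(z^4u_i)\le\Delta_{i+1}/2$. ∎

### 3.3 There are no classes of intermediate size

**Lemma 10.** *If $|\bar a|\le z^3$ and $x\in W$ is not algebraic over $\bar a$, then $h(x\mid\bar a)\ge\dim W-\Delta_2$.*

*Proof.* **Choosing a minimal class.** Consider pairs $(\bar b,X)$ in which $\bar b$ extends $\bar a$, $|\bar b|\le3z^{250}$, and $X$ is a nonalgebraic class over $\bar b$ inside the class of $x$ over $\bar a$. Choose one minimizing
$$\Phi=\log|X|+\eta\Big(2|\bar b|-\frac{\mathrm{rk}(\bar b)}{4z^2}\Big).$$
By Lemma 7, $\eta|\bar b|\le\Phi\le n+2\eta z^3$. So $|\bar b|\le2z^{250}$.

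Put $\mu=\log|X|>n/z^3$, and let $|\bar e|\le z^{10}$. Since $\mu>\eta$, the set $X$ contains a nonalgebraic class over $(\bar b,\bar e)$. For every such class $X'$, minimality gives
$$(\mu-\log|X'|)+\frac{\eta}{4z^2}\big(\mathrm{rk}(\bar b,\bar e)-\mathrm{rk}(\bar b)\big)\le2\eta|\bar e|.$$
Both terms on the left are nonnegative. Hence $\bar b$ is slow, and
$$\log|X'|\ge\mu-2\eta|\bar e|.\tag{2}$$

**Finding a sumset that stops growing.** Call $(x_1,\dots,x_s)\in X^s$ *free* if each $x_k$ is nonalgebraic over $(\bar b,x_1,\dots,x_{k-1})$ but algebraic over $(\bar b,y)$, where $y=x_1+\dots+x_s$. Tuples of length one are free.

For a free tuple with $s\le2z^3$, inequality (2) gives $h(\bar x\mid\bar b)\ge s\mu-s^2\eta$. Lemma 7 gives $h(\bar x\mid\bar b,y)\le s\eta$. Therefore
$$h(y\mid\bar b)\ge s\mu-2s^2\eta.\tag{3}$$
For $s=2z^3$ this would exceed $n$. So for some $s<2z^3$ there is a free $s$-tuple but no free $(s+1)$-tuple. Fix such a tuple $\bar x$, with sum $y$. Let $P$ and $Y$ be their classes over $\bar b$.

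Write any $w\in Y+X$ as the sum of the entries of $(\bar x',x')\in P\times X$. At most $p^{s\mu+\eta}$ values of $w$ arise with $x'$ algebraic over $(\bar b,\bar x')$.

In the remaining case, since $(\bar x',x')$ is not free, one of its entries is nonalgebraic over $(\bar b,w)$. By (2), $w$ then has at least $p^{\mu-2\eta}$ representations in $X^{s+1}$. There are at most $p^{s\mu+2\eta}$ such $w$.

Together with (3), this gives $|Y+X|\le p^{O(s^2\eta)}|Y|$. The set $Y+Y$ lies in the $2s$-fold sumset of $X$, so Plünnecke's inequality gives $|Y+Y|\le p^{O(z^9\eta)}|Y|$.

**Conclusion.** By (T2), some $U\le W$ is $\Lambda_0$-close to $Y$. By (3), $\dim U\ge n/z^4$. Since Test 2 fails, Lemma 8(a) gives
$$h(y\mid\bar b)\ge\dim W-O(zu_0)-\Lambda_0\ge\dim W-\Delta_1.$$
Lemma 9 now yields $\lambda\in F$ with $h(x_1-\lambda y\mid\bar b)\le\Delta_2/2$. Since $x_1$ is nonalgebraic over $\bar b$, we have $\lambda\ne0$. So $y$ is a linear combination of $x_1$ and $x_1-\lambda y$, and
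$$h(x\mid\bar a)\ge\mu\ge h(y\mid\bar b)-\Delta_2/2\ge\dim W-\Delta_2.\qquad∎$$

**Lemma 11.** *If $|\bar a|\le z^3$, then $\mathrm{acl}(\bar a)=\langle\bar c,\bar a\rangle$.*

*Proof.* Take a shortest $\bar a$ over which some $x\notin\langle\bar c,\bar a\rangle$ is algebraic. By Lemma 7, $\bar a$ is nonempty.

No entry of $\bar a$ is algebraic over its predecessors. Otherwise, by minimality, it would lie in their span together with $\bar c$ and could be deleted. Lemma 10 and the chain rule give $h(\bar a)\ge\dim M-|\bar a|\Delta_2$, where $M$ is the direct sum of the sorts of the entries.

By Lemma 9, $h(x-\lambda(\bar a))\le\Delta_3<n/z^3$ for a linear combination $\lambda(\bar a)$. So $x-\lambda(\bar a)\in\mathrm{acl}(\emptyset)=\langle\bar c\rangle$, a contradiction. ∎

### 3.4 Amplifying a proper class

**Lemma 12.** *Let $|\bar a|<z^3$. Suppose a class $X\subseteq W$ over $\bar a$ has relative density $\alpha\le1/2$ in its $\Gamma_{(\bar a)}$-orbit $O$. Then, for some $a\in W$, some class of vectors over $(\bar a,a)$ has relative density at most $\alpha^{3/2}$ in its $\Gamma_{(\bar a,a)}$-orbit.*

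*Proof.* Write $\mathrm{dn}$ for density in $W$. Since $|O|>1$, the orbit $O$ avoids $\langle\bar c,\bar a\rangle$. Lemmas 10 and 11 give $\mathrm{dn}(X)\ge p^{-\Delta_2}$.

Put $\varphi=1_X-\alpha1_O$, $\kappa=p^{-n/(2z^3)}$ and $\omega=e^{2\pi i/p}$. Define $B_0$ on $W\times W$ to be $B$ if $W^\dagger=W$, and zero otherwise. For $\lambda\in F$, let $\beta=\mathrm{Tr}_{F/\mathbb F_p}(\lambda B_0)$ and
$$(T_\lambda\psi)(a)=\mathbb E_{x\in W}\,\psi(x)\varphi(x+a)\omega^{\beta(x,a)}.$$
We claim that $\|T_\lambda\|\le\kappa$ on $L^2(W)$ with the uniform probability measure.

*First case: $\beta=0$, or the type is orthogonal, or it is unitary and $\lambda=\bar\lambda$.* Here
$$\beta(x,a)=q(x+a)-q(x)-q(a)$$
for a function $q:W\to\mathbb F_p$ that depends only on $Q(x)$. It is zero, or the trace of $\lambda Q$ from the field of values of $Q$. Thus $\|T_\lambda\|$ is the largest modulus of a Fourier coefficient
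$$\mathbb E_x\,\varphi(x)\omega^{q(x)+\mathrm{Tr}B(x,y)},\qquad y\in W^\dagger.$$
This coefficient depends only on the class of $y$ over $\bar a$. By Parseval's identity, at most $\kappa^{-2}=p^{n/z^3}$ coefficients exceed $\kappa$ in modulus. Any corresponding $y$ is therefore algebraic, and lies in $\langle\bar c,\bar a\rangle$ by Lemma 11. But then the phase is constant on $O$, so the coefficient is zero.

*Second case: all other $\lambda$.* The type is unitary with $\lambda\ne\bar\lambda$, or symplectic with $p$ odd and $\lambda\neq0$. So $\beta(v,w)-\beta(w,v)$ is nondegenerate. Define unitary operators
$$(\rho_v\psi)(x)=\omega^{-\beta(x,v)}\psi(x+v).$$
Substitution gives
$$(T_\lambda\rho_v\psi)(a)=\omega^{-\beta(v,a-v)}(T_\lambda\psi)(a-v),\qquad \rho_v\rho_w=\omega^{\beta(w,v)-\beta(v,w)}\rho_w\rho_v.$$
By the first identity, every $\rho_v$ commutes with $T_\lambda^*T_\lambda$. By the second, their restrictions to an eigenspace afford distinct characters under conjugation, so they are linearly independent. Each eigenspace thus has dimension at least $|W|^{1/2}$. Since $\mathrm{tr}(T_\lambda^*T_\lambda)\le1$, we get $\|T_\lambda\|^2\le|W|^{-1/2}\le\kappa^2$. This proves the claim.

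For $a\in W$ and $c\in F$, let $C=\{x:B_0(x,a)=c\}$ and put
$$m(a,c)=\alpha^2\,\mathrm{dn}(O\cap(O-a)\cap C),\qquad e(a,c)=\mathrm{dn}(X\cap(X-a)\cap C)-m(a,c).$$
Expand $1_C$ in additive characters of $F$, and use
$$1_X(x)1_X(x+a)-\alpha^21_O(x)1_O(x+a)=1_X(x)\varphi(x+a)+\alpha\varphi(x)1_O(x+a).$$
This gives
$$\sum_c|e(a,c)|\le\sum_\lambda\big(|(T_\lambda1_X)(a)|+|(T_{-\lambda}1_O)(-a)|\big).$$
Therefore
$$\mathbb E_a\sum_c(|e(a,c)|+\kappa)\le3|F|\kappa<\tfrac1{10}\mathrm{dn}(X)^2=\tfrac1{10}\,\mathbb E_a\sum_cm(a,c).$$
Choose $(a,c)$ with $|e(a,c)|+\kappa\le m/10$, where $m=m(a,c)$.

The span $\langle\bar c,\bar a,a\rangle$ has density at most $\kappa$ in $W$. Remove it from $O\cap(O-a)\cap C$ and from $X\cap(X-a)\cap C$, obtaining $O'$ and $X'$. By Witt's theorem, $O'$ is a single $\Gamma_{(\bar a,a)}$-orbit. The set $X'\subseteq O'$ is a union of classes over $(\bar a,a)$. Moreover,
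$$0<0.9m\le\mathrm{dn}(X')\le1.1m,\qquad\mathrm{dn}(O')\ge0.9m/\alpha^2.$$
So any class in $X'$ has relative density at most $\frac{11}9\alpha^2\le\alpha^{3/2}$. ∎

**Proof of Proposition 6.** Since $\chi$ is nonconstant, some class of tuples of length at most $6z^2$ is smaller than its orbit. By the chain rule, for some $\bar a$ with $|\bar a|<6z^2$, a $\Gamma_{(\bar a)}$-orbit of vectors contains two classes. One of them has relative density at most $1/2$.

Applying Lemma 12 $O(\log n)$ times produces a nonempty class of vectors with relative density below $p^{-n}$, which is impossible. Hence one of the two tests succeeds. ∎

## 4. From a string to a colouring

**Proposition 13.** *Let $S$ be a classical product with all $d\ge n/z$, and let $\Gamma=S_{(\bar c)}$ with $|\bar c|\le z^2$. Let $H\le\mathrm{GL}(V)$, and let $\pi:H\to\Gamma$ be an epimorphism whose kernel $R$ is a $p$-group. Suppose $D\subseteq V$ is partitioned into blocks $D_w$ indexed by a sort $W$, with $D_w^h=D_{w\pi(h)}$.*

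*Given strings $f,f'$ on $D$, one can do one of the following:*

- *(A) determine $\mathrm{Iso}_H(f,f')$;*
- *(B) find a proper subgroup $H'<H$ with $\pi(H')=\Gamma$, and one coset of it containing $\mathrm{Iso}_H(f,f')$;*
- *(C) find colourings $\chi,\chi'$ as in Proposition 6 with $\pi(\mathrm{Iso}_H(f,f'))\subseteq\mathrm{Iso}_\Gamma(\chi,\chi')$.*

*This takes time $p^{O(nz^2)}$ and $p^{O(nz^2)}$ string-isomorphism calls, each on one block under a subgroup of $H$ fixing that block.*

*Proof.* If $f$ is $H$-invariant, the answer is $H$ or empty. Assume it is not.

Extend $\bar c$ to a tuple $\bar a_1$ with nondegenerate span. Obtain $\bar a_2$, and then $\bar a_3$, by appending in every factor $z$ hyperbolic pairs, orthogonal to each other and to all earlier entries. We can take $|\bar a_3|\le6z^2$.

Put $\Gamma_j=S_{(\bar a_j)}$ and $H_j=\pi^{-1}(\Gamma_j)$. Each $\Gamma_j$ is a classical product. Witt's theorem gives:

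> (†) For $j=1,2$, the group $\Gamma_j$ can move any tuple with at most $z/2$ entries in each factor into $\langle\bar a_{j+1}\rangle$.

An $H_3$-invariant function $\theta$ of strings defines a colouring of the orbit $\bar a_3^\Gamma$ by
$$\chi_f\big(\bar a_3^{\pi(h)^{-1}}\big)=\theta(f^h).$$
This is well defined, and $\chi_{f^g}=\chi_f^{\pi(g)}$. So we obtain (C) whenever we can evaluate such a $\theta$ on the $H$-orbits of $f$ and $f'$, and it is nonconstant on the first.

**Step 1: individual blocks.** Let $\theta$ record the $H_3$-isomorphism classes of the restrictions to the blocks $D_w$ with $w\in W\cap\langle\bar a_2\rangle$. The permitted calls compute the resulting colourings by pairwise comparison.

Suppose $\chi_f$ is constant. We claim that the following holds with $K=R$:
$$f^h|_{D_w}\text{ lies in the }K\text{-orbit of }f|_{D_w}\quad\text{for all }h\in H,\ w\in W.\tag{4}$$

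First let $w\in\langle\bar a_2\rangle$, and let $A$ be the stabilizer of $f|_{D_w}$ in $H_2$. For each $h\in H$ there is $h_3\in H_3$ with $f^{hh_3}=f$ on $D_w$. Taking $h\in H_2$ shows that $H_2=AH_3$.

By (†), $\pi(A)$ has the same orbits as $\Gamma_2$ on tuples of length at most $z/2$. Lemma 3 gives $\pi(A)=\Gamma_2$. Hence $H_3\le H_2=AR$, which proves (4) for this $w$. Every $H$-orbit on $W$ meets $\langle\bar a_2\rangle$, and $R$ is normal, so (4) follows for all $w$.

**Step 2: an affine obstruction.** Take the lower exponent-$p$ central series of $R$. Condition (4) holds for $R$ and fails for the trivial group. Find consecutive terms $K>K'$ such that it holds for $K$ and fails for $K'$. It suffices to test generators of $H$, using (T1).

Let $\mathcal A_w$ be the set of $K'$-orbits within the $K$-orbit of $f|_{D_w}$. The elementary abelian group $K/K'$ is transitive on $\mathcal A_w$. So $\mathcal A_w$ is an affine space over a quotient $M_w$ of $K/K'$, with $\dim M_w\le n^2$.

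By (4), $H$ acts affinely on $\mathcal A=\prod_w\mathcal A_w$. The subgroup $R$ fixes every block and centralizes $K/K'$, so it acts by translations. The dimension of $\mathcal A$ is $p^{O(n)}$, and (T1) lets us compute coordinates and the action in time $p^{O(n)}$.

The string $f$ defines a point $\sigma(f)\in\mathcal A$. This point is not $H$-fixed, because (4) fails for $K'$. Let $\mathcal X$ be the affine span of its orbit, and let $Y\ne0$ be the translation space of $\mathcal X$. Let $J\le Y$ be the group of translations induced by $R$. Both $Y$ and $J$ are $\Gamma$-modules, and $\dim J\le n^2$.

If $f'$ does not define a point of $\mathcal X$, there is no isomorphism and we have (A). Assume that it does.

If $J=Y$, then $R$ is transitive on $\mathcal X$. The stabilizer $H'$ of $\sigma(f)$ is proper and satisfies $H'R=H$. The elements carrying $\sigma(f)$ to $\sigma(f')$ form one coset of $H'$. Both are computed by linear algebra from the homomorphism $R\to J$. This gives (B).

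If $J\ne Y$, we show that there is a nonconstant $H_3$-invariant affine function $\mathcal X\to\mathbb F_p$. Linear algebra then finds one. Its composite with $\sigma$ gives (C), because the orbit of $\sigma(f)$ spans $\mathcal X$.

**Step 3: modules of small degree.** Fix a prime $r\in\{3,5\}$ different from $p$. A *cycle* of $\Gamma_j$ is an element that, in every factor, cyclically permutes $r$ mutually orthogonal hyperbolic pairs and fixes their orthogonal complement pointwise. Its *support* is the span of these pairs. Cycles are *disjoint* if their supports are orthogonal.

By Witt's theorem, two lists of disjoint cycles of the same length, at most $n/z^5$, are conjugate. Cycles generate $\Gamma_j$, because a cycle is noncentral in every quasisimple factor.

For a cycle $t$, define the idempotent
$$\varepsilon(t)=1-r^{-1}(1+t+\dots+t^{r-1})\in\mathbb F_p\Gamma_j.$$
It annihilates exactly the vectors fixed by $t$. Say that a $\Gamma_j$-module has *degree at most two* if it is annihilated by $\varepsilon(t_1)\varepsilon(t_2)\varepsilon(t_3)$ for all disjoint cycles $t_1,t_2,t_3$. This property passes to direct sums and subquotients.

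*Every module of dimension at most $n^2$ has degree at most two.* To see this, take $k=\lfloor n/z^5\rfloor$ disjoint cycles. They generate $(\mathbb Z/r)^k$, whose normalizer induces all permutations and inversions of the generators. Over $\overline{\mathbb F}_p$, the module splits into characters of this group. A character that is nontrivial on $s\ge3$ generators has at least $\max\{\binom ks,2^s\}>n^2$ conjugates, so it cannot occur.

Next we find an affine $\Gamma_2$-space $\mathcal Z$ of positive dimension that is an $H_2$-equivariant quotient of $\mathcal X$, and whose translation module has degree at most two. Let $\mathrm{res}$ be projection onto the coordinates $w\in W\cap\langle\bar a_2\rangle$.

If $\mathrm{res}(Y)\ne\mathrm{res}(J)$, take $\mathcal Z=\mathrm{res}(\mathcal X)/\mathrm{res}(J)$. Its translation module is a subquotient of a direct sum of $\Gamma_2$-modules $M_w$, each of dimension at most $n^2$.

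Otherwise take $\mathcal Z=\mathcal X/J$. It suffices to show that $Y$ has degree at most two for $\Gamma_1$. Let $y\in Y$ and $w\in W$, and let $\varepsilon$ be the product of the idempotents of three disjoint cycles of $\Gamma_1$. We must show that $(y\varepsilon)_w=0$.

By (†), after conjugating in $\Gamma_1$ we may assume that $w$ and the three supports lie in $\langle\bar a_2\rangle$. The cycles then commute with $\mathrm{res}$. Since $\dim J\le n^2$,
$$\mathrm{res}(y\varepsilon)=\mathrm{res}(y)\varepsilon\in\mathrm{res}(J)\varepsilon=\mathrm{res}(J\varepsilon)=0,$$
as required.

**Step 4: the invariant function.** Let $Z\ne0$ be the translation module of $\mathcal Z$. Choose disjoint cycles $t_1,t_2$ of $\Gamma_2$ supported in $\langle\bar a_3\rangle$.

If $Z\varepsilon(t_1)=0$, then $\Gamma_2$ acts trivially on $Z$. It therefore acts on $\mathcal Z$ by translations, and hence trivially, since it is perfect. Any nonconstant affine function on $\mathcal Z$ will do.

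Otherwise, put $\varepsilon=\varepsilon(t_1)\varepsilon(t_2)$ if this does not annihilate $Z$, and put $\varepsilon=\varepsilon(t_1)$ if it does. In both cases $Z\varepsilon\ne0$, and $Z\varepsilon\,\varepsilon(t)=0$ for every cycle $t$ of $\Gamma_3$. So $\Gamma_3$ fixes $Z\varepsilon$ pointwise.

The idempotent $\varepsilon$ has coefficient sum zero. Hence $x\mapsto x\varepsilon$ is a well-defined affine map from $\mathcal Z$ onto $Z\varepsilon$. It commutes with $\Gamma_3$, so it is $\Gamma_3$-invariant. Composing it with a nonzero linear functional gives the required function. ∎

## 5. Proof of Theorem 1

### 5.1 The algorithm

The procedure **Solve** receives a group $H\le\mathrm{GL}(V)$, an $H$-invariant flag, an $H$-invariant coset $D$ of a member of the flag, and two strings. It returns $\mathrm{Iso}_H(f|_D,f'|_D)$. Initially $H=G$, the flag is $0<V$, and $D=V$. If $|D|=1$, the answer is immediate.

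To *branch* over cosets $H'g$ means to solve each instance $(H',f,f'^{\,g^{-1}})$, multiply its answer by $g$, and merge the results. Unless cosets are specified, we use all cosets of $H'$. Flags are inherited by subproblems and are only ever refined.

**Stage 1: separate the small and large parts.** Throughout this stage, keep the flag refined to a composition series for the current group. Apply the following rules as long as possible, giving priority to (a). In both, $L\ne1$ is the group induced on a factor of the flag, and $m$ is the dimension of that factor.

- (a) If $|L|\le p^{2mn/z}$, branch to the kernel of the action on that factor.
- (b) If the pointwise stabilizer of some set of at most $z+1$ vectors of that factor has only composition factors of dimension at most $m/2$ on it, branch to this stabilizer.

Such vectors are found by exhaustive search.

*Claim. When neither rule applies, each $L$ satisfies $S\le L\le\widetilde S$ for a classical group $S$ with $d\ge n/z$.*

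Choose a classical structure on the factor with $L\le\widetilde S$, taking $F$ as large as possible and then $S$ as small as possible. Since $p^{2mn/z}<|L|\le mp^{md}$, we have $d\ge n/z$.

Suppose $S\not\le L$, and apply (T4). Irreducibility excludes case 1, our choice excludes case 5, and the order of $L$ excludes case 6. Let $\zeta$ generate $F$ over $\mathbb F_p$.

- In case 2, $|L|\le p^{m^2/t+O(m\log n)}$, so $t\le z$. Fixing a nonzero vector in each summand stabilizes every summand.
- In case 3, put $k=\dim_FW_1$. Then $|L|\le mp^{2m^2/k^2}$, so $k\le z$. Choose a basis $v_1,\dots,v_k$ of $W_1$ and a nonzero $w\in W_2$. An element fixing all $v_i\otimes w$ and $\zeta v_1\otimes w$ is $F$-linear and scalar on $W_1$. It therefore preserves every $v_i\otimes W_2$.
- In case 4, fix $v$ and $\zeta v$ for some nonzero $v\in W_0$. Distinct scalar multiples of $W_0$ intersect trivially. So the stabilizer is $F$-linear and preserves each multiple. The factor is a direct sum of at least two of these multiples.

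In each case rule (b) applies, a contradiction. This proves the claim.

There are now at most $z$ nontrivial factors, and the degrees of their fields sum to at most $z$. Finish the stage as follows.

- (c) Let $\bar H$ be the group induced on the direct sum of all factors. Branch to the preimage of $\bar H^\infty$.

By (T5), the index is $p^{O(z)}$. The induced group becomes a direct product $S$ of classical groups, and each nontrivial factor of the flag is a natural module or its dual. The fields, forms and module identifications are found by linear algebra. The kernel $R$ of $\pi:H\to S$ is a $p$-group.

Let $V_j$ be the member of the flag of which $D$ is a coset, and put $W=V_j/V_{j-1}$. The *blocks* are the cosets of $V_{j-1}$ in $D$.

**Stage 2: $W$ is a trivial module.** There are $p$ blocks. Branch to the subgroup fixing all of them, which has index at most $p$. Call Solve on the blocks one after another, each time within the coset returned by the previous call.

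**Stage 3: $W$ is nontrivial.** If $p=2$, first replace every symplectic factor of $S$ by a subgroup $\Omega^+$, and branch to the preimage. Now $S$ is a classical product and $W$ is one of its sorts.

The group $R$ acts on the affine space of blocks by translations, and these form a submodule of $W$. If the submodule is $W$, branch to a block stabilizer, which still maps onto $S$. If it is zero, then $S$ acts on the blocks. The factors of $S$ that are trivial on $W$ act trivially on the blocks, since they are perfect. The vanishing of $H^1$ in (T5) then gives a fixed block.

In either case, taking the fixed block as origin identifies the blocks equivariantly with $W$. These preparations have total index $p^{O(n)}$.

The hypotheses of Proposition 13 now hold with $\bar c$ empty. We repeat the following *round*. Apply Proposition 13, using Solve for its calls on blocks, which we term *side calls*.

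- In case (A), return the answer.
- In case (B), pass to the single coset of $H'$ and start another round.
- In case (C), apply Proposition 6 and branch over the resulting cosets of $\pi^{-1}(\Gamma')$. If $\Gamma'$ is returned as the pointwise stabilizer in $S$ of a span of at most $z^2$ vectors, take these as the new $\bar c$ and start another round. Otherwise *restart*, by calling Solve afresh on $D$.

Every branching covers all isomorphisms, so the procedure is correct provided it terminates.

### 5.2 Running time

Consider a path from the root of the execution tree. Along it the group only shrinks, starting from order at most $p^{n^2}$.

The dimension of $D$ drops at most $n$ times. A side call lowers it by at least $n/z$, so the path contains at most $z$ side calls.

Between entering Stage 3 and restarting, the group shrinks by a factor of at least $p^{nz/2}$. This follows from (1) if more than $z^2$ independent vectors have been fixed, and from Proposition 6 otherwise. Thus the path contains at most $2n/z$ restarts. It therefore has $O(n)$ calls to Solve and $O(n/z)$ entries into Stage 3.

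Every continuation after a round passes to a proper subgroup, as does every use of rule (a) or (b). So the path has length $O(n^2)$.

To count leaves, assign charges to edges. At a round with $t$ continuations and $s$ side calls, charge $t(1+n^{-2})$ for each continuation and $s(n^2+1)$ for each side call. At any other node, charge each edge the number of children. The reciprocals of the charges at a node sum to at most one. Hence the number of leaves is at most the largest product of charges along a path.

The contributions to this product are as follows.

- **Rule (a).** The factors it treats become trivial permanently, so their dimensions sum to at most $n$. The total is at most $p^{2n^2/z}$.
- **Rule (b).** It applies only to factors of dimension greater than $2n/z$. Treated factors with dimensions in one range $(2^k,2^{k+1}]$ occupy disjoint intervals of the flag. So the rule is used $O(z)$ times, and the total is $p^{O(nz^2)}$.
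- **Step (c) and Stage 2.** The total is $p^{O(nz)}$.
- **Preparations in Stage 3.** The total is $p^{O(n^2/z)}$.
- **Side calls.** The total is $p^{O(nz^3)}$.
- **Continuations after rounds.** Passing from $H$ to $H'$ uses at most $|H:H'|^{1/z}$ cosets. These bounds telescope to at most $p^{n^2/z}$. The factors $1+n^{-2}$ contribute a constant.

The tree therefore has $p^{O(n^2/z)}$ nodes. Each takes time $p^{O(n^2/z)}$, apart from its recursive calls. Since $z=\lfloor n^{1/600}\rfloor$, Theorem 1 follows. ∎
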